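# Three-dimensional and degenerate unsteady separation for the viscous Prandtl system

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Lagrangian theory of unsteady separation assumes that the tangential position of the fluid particles stays smooth when the boundary layer blows up. We prove this for the viscous Prandtl system in two and three dimensions, with any analytic outer flow, for large analytic data satisfying a transversality or a symmetry condition. In three dimensions, large multiples of an open and dense set of data then separate through the singularity predicted by Van Dommelen and Cowley: a ridge of height $(T-t)^{-1/4}$, length $(T-t)^{1/2}$ and width $(T-t)^{3/2}$. In two dimensions, we show that the symmetric profile of Collot, Ghoul and Masmoudi is stable among odd viscous solutions, and that viscous solutions attain an infinite family of degenerate inviscid profiles.

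## 1. Introduction

Let $d\in\{1,2\}$ and $\mathcal H=\mathbb T^d\times[0,\infty)$. In dimension $d+1$, the Prandtl system with viscosity $\nu>0$ reads
$$
\begin{cases}
u_t+u\cdot\nabla_xu+vu_y-\nu u_{yy}=f,\\
\operatorname{div}_xu+v_y=0,\\
u|_{y=0}=0,\quad v|_{y=0}=0,\quad \lim_{y\to\infty}u=u^E,
\end{cases}\qquad (x,y)\in\mathcal H. \tag{1.1}
$$
The outer flow $u^E(t,x)\in\mathbb R^d$ is given, and $f=-\nabla_xp^E=u^E_t+u^E\cdot\nabla_xu^E$.

### 1.1. Historic background

#### 1.1.1. Separation in Lagrangian variables

Let $(x,y)(t,\xi)$ be the position of the particle that starts from $\xi=(X,Y)$. This map preserves volume. Hence $\partial_y$ becomes a vector field $D$ determined by $x$ alone, and $x$ solves a closed equation:
$$
x_{tt}=\nu D^2x_t+f(t,x),\qquad Dg:=\det\nabla_\xi(x,g). \tag{1.2}
$$
The height is recovered by solving $Dy=1$ along the *fibres* $\{x=\text{const}\}$. We call $(t,\xi)$ *critical* if $D$ vanishes there.

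Van Dommelen and Shen [21] found numerically that $x$ remains smooth and acquires a critical point, which sends $y$ to infinity. Taking this smoothness as a hypothesis, Van Dommelen and Cowley [20] derived the structure of three-dimensional separation and of its symmetric variants. The review [4] gives an account of this theory.

#### 1.1.2. Existence and instabilities

System (1.1) is locally well-posed for analytic data [10, 18] and for Gevrey data [5, 13]. Its linearisation is ill-posed in Sobolev spaces around non-monotone planar shear flows [7]. In three dimensions, monotonicity does not prevent this [14]. The viscous term in (1.2) therefore causes a loss of derivatives, and it cannot be treated as a harmless perturbation even when $\nu$ is small.

#### 1.1.3. Rigorous results on singularities

E and Engquist [6], and then Kukavica, Vicol and Wang [11], proved blow-up for odd planar solutions, using the equation satisfied by $u_x$ on the axis. Collot, Ghoul, Ibrahim and Masmoudi [2] found the stable blow-up pattern of that equation, and constructed the solution in a region $|x|\lesssim(T-t)^{7/4}$ around the axis.

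When $\nu=0$, equation (1.2) is an ordinary differential equation and $x$ is automatically smooth. After Hong and Hunter [8], Collot, Ghoul and Masmoudi [3] determined the lifespan in this case for $d=1$. They also constructed a generic and a symmetric self-similar profile, and proved that the first appears generically. They left the viscous problem, including the stability of the symmetric profile, for later work. Inviscid singularities at the wall for $d=2$ are studied in [12]. We know of no rigorous description of a fully three-dimensional singularity of (1.1).

### 1.2. Results

#### 1.2.1. Smoothness of the characteristics and time of separation

For $0<r\le1/4$ let $\Omega_r=\{|\operatorname{Im}x|<r,\ |\arg y|<r\}$. For $g$ holomorphic on $\Omega_r$ set
$$
g^\sharp(s)=\sup_{\Omega_r\cap\{|y|\ge s\}}|g|,\qquad |g|_r=g^\sharp(0)+\|g^\sharp\|_{L^2(0,\infty)}.
$$
Let $\mathcal B_r$ be the space of such $g$ that vanish at $y=0$, with norm $\sum_{k\le2}|\partial_y^kg|_r$. Let $\mathcal E_r$ be the Banach space of real fields $(1-e^{-y})u_\infty(x)+g$, with $u_\infty$ bounded and holomorphic and $g\in\mathcal B_r$.

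An *analytic solution* on $[0,T)$ is a classical solution that is bounded in some $\mathcal E_{r'}$ on each $[0,T']$, $T'<T$. By Proposition 2.1 there is a unique maximal one.

A *shape* is an element $U\in\mathcal E_r$ with $U_\infty$ constant. Let $T_0$ be the first critical time of the inviscid map $x^U=X+tU(\xi)$, and $\Sigma$ the set of its critical points at that time. If $T_0<\infty$ we fix $0<Y_-<Y_+$ such that $(T_0+1)|\nabla_XU|\le1/8$ for $Y\notin(Y_-,Y_+)$. In particular $\Sigma$ is compact.

**Definition 1.1.** Let $U$ be a shape with $T_0<\infty$.

- $U$ is *transversal* if, for $x^U$, the matrix $\nabla_{t,\xi}D$ has rank two on $\{T_0\}\times\Sigma$, and if $\Sigma$ is a single point when $d=2$.
- $U$ is *symmetric* if $d=1$, $U$ is odd in $X$, $\Sigma=\{(0,Y_0)\}$, and $U_{XXX},U_{XYY}>0$ at this point.

For $d=1$, transversality means $\nabla U_Y\ne0$ on $\Sigma$. We work under the following assumption.

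**(H$_\varepsilon$)** One has $0<\nu\le\varepsilon$ and $\|u_0-U\|_{\mathcal E_r}\le\varepsilon$, and $u_0\to u^E(0)$ as $y\to\infty$. The functions $u^E,f$ are holomorphic for $\operatorname{dist}(t,[0,T_0+1])<r$ and $|\operatorname{Im}x|<r$, with $|u^E-U_\infty|\le\varepsilon$ and $|f|\le\nu$. If $U$ is symmetric, $u_0$ and $u^E$ are odd.

**Theorem 1 (Lagrangian regularity).** *Let $U$ be transversal or symmetric, and assume (H$_\varepsilon$) with $\varepsilon$ small enough. Let $T$ be the maximal time of the analytic solution.*

1. *One has $|T-T_0|\le C\varepsilon$.*
2. *The map $x$ is $C^\infty$ on $[0,T]\times\{Y>0\}$. For every $k$ and every compact $\mathcal K\subset\{Y>0\}$, $\|x-x^U\|_{C^k([0,T]\times\mathcal K)}\le C_{k,\mathcal K}\,\varepsilon$. The functions $u,u_y,u_{yy}$ are bounded on $[0,T)\times\mathcal H$.*
3. *The time $T$ is the first critical time of $x$. Along every particle that is critical at time $T$, one has $y\to\infty$ and $u_y\to0$. Moreover $\int_0^T\|\operatorname{div}_xu\|_{L^\infty}dt=\infty$.*

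**Remark 1.2 (Large data).** Fix $\nu=1$, a shape $U$ as in Theorem 1 with $U_\infty=0$, and any outer flow that is bounded and holomorphic for $|\operatorname{Im}x|<r$ and $t$ near $0$, together with its pressure gradient. Take the datum $\lambda U+u_1$, where $u_1\in\mathcal E_r$ tends to $u^E(0)$. Then $\lambda^{-1}u(t/\lambda,x,y)$ satisfies (H$_\varepsilon$) with $\nu=1/\lambda$ and $\varepsilon=O(1/\lambda)$, provided $u_1$ and $u^E$ are odd in the symmetric case. So our results apply for all large $\lambda$, and the lifespan is $T_0\lambda^{-1}+O(\lambda^{-2})$.

#### 1.2.2. Self-similar profiles

We call a polynomial $P(a,b)$ *admissible* if, for some $\alpha>0$ and $0<\beta<1$,
$$
P(s^\alpha a,s^\beta b)=s^{1+\alpha}P(a,b),\qquad P_a\ge0,\qquad \nabla P\ne0\ \text{ outside the origin}.
$$
The level curves of $a+P$ are graphs over $b\in\mathbb R$. Following [3], we set
$$
\Phi_P(a,b)=\Big(a+P(a,b),\ \int_{-\infty}^b\frac{db'}{1+P_a}\Big),
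$$
where the integral is taken along the level curve through $(a,b)$. Let $\mathcal Y_P(\mathcal X)$ be the integral over the whole curve $\{a+P=\mathcal X\}$. The proof of Lemma 5.1 shows that $\mathcal Y_P$ is finite, and that $\Phi_P$ is a homeomorphism onto $\{0<\mathcal Y<\mathcal Y_P(\mathcal X)\}$. The associated profile is $\Theta_P=-a\circ\Phi_P^{-1}$.

Up to normalisation, $P=a^3+b^2$ gives the generic profile of [3], and $P=a^3+ab^2/4$ gives the symmetric one.

#### 1.2.3. Generic three-dimensional separation

**Definition 1.3.** Let $d=2$. A smooth map $x$ has a *generic first singularity* if it has exactly one critical point at its first critical time, and if at this point:

- $\nabla_{t,\xi}D$ has rank two, so that $\mathcal S=\{D=0\}$ is locally a surface;
- $t|_{\mathcal S}$ has a nondegenerate minimum;
- the Hessian of $\ell\cdot x$ is not zero on $\ker\nabla_\xi x$, where $\ell\ne0$ satisfies $\nabla_\xi(\ell\cdot x)=0$.

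A shape $U$ is *generic* if $x^U$ has a generic first singularity.

We measure the thickness of the layer by the height $H(t,x)$ of the material surface $\{Y=Y_+\}$ above $x$.

**Theorem 2 (Generic three-dimensional separation).** *Let $d=2$. Generic shapes are open and dense among shapes with a given $U_\infty$. Let $U$ be generic and assume (H$_\varepsilon$) with $\varepsilon$ small enough. Then exactly one particle $\xi_*$ is critical at time $T$, and the following holds.*

- *Location and height. $H$ stays bounded outside any neighbourhood of $x(T,\xi_*)$, and $\max_xH\approx(T-t)^{-1/4}$.*
- *Self-similarity. After a rotation of the tangential axes, set $z=x_2-x_2(t,\xi_*)$. There are constants $c_1,c_2,h>0$, a vector $\mathbf e$ with first component $c_1$, and smooth functions $\phi(t,z)$, $u^*(t,z)$ and*
$$
\mu(t,z)=\big(c_1(T-t)+c_2z^2\big)(1+o(1))
$$
*such that, with $P=a^3+b^2$, at $x_1=\phi+\mu^{3/2}\mathcal X$ and $y=h\mu^{-1/4}\mathcal Y$,*
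$$
u=u^*+\mu^{1/2}\big(\Theta_P(\mathcal X,\mathcal Y)\,\mathbf e+o(1)\big),\qquad H=h\mu^{-1/4}\big(\mathcal Y_P(\mathcal X)+o(1)\big).
$$
*The limits are taken as $(t,z)\to(T,0)$, locally uniformly for $0<\mathcal Y<\mathcal Y_P(\mathcal X)$.*

The layer thus erupts along the curve $x_1=\phi(t,z)$, in the form of the ridge described formally in [20].

#### 1.2.4. Symmetric and degenerate singularities

Let $d=1$. We say that a solution *separates with profile $P$* if there are $c,h>0$ and a smooth $x^*(t)$ such that, with $\mu=c(T-t)$, at $x=x^*+\mu^{1+\alpha}\mathcal X$ and $y=h\mu^{\beta-1}\mathcal Y$,
$$
u=\dot x^*+c\mu^\alpha\big(\Theta_P(\mathcal X,\mathcal Y)+o(1)\big),\qquad H=h\mu^{\beta-1}\big(\mathcal Y_P(\mathcal X)+o(1)\big),
$$
locally uniformly as $t\uparrow T$.

**Theorem 3 (Symmetric and degenerate profiles).** *Let $d=1$.*

1. *If $U$ is symmetric and (H$_\varepsilon$) holds with $\varepsilon$ small enough, the solution separates with profile $a^3+ab^2/4$, and $x^*=0$.*
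2. *Let $P$ be admissible with $\alpha<\beta$, and let $\nu=1$ and $u^E=0$. Then some datum in $\mathcal E_r$ produces a solution that separates with profile $P$.*

We add three comments on these results.

*1.* Part 1 is the stability statement proposed in [2, 3]. It describes the solution at the scale $|x|\approx(T-t)^{3/2}$, beyond the region reached in [2], and it shows that no other singularity occurs earlier. It applies for instance to $u_0=-\lambda ye^{-y}\sin x$ with $\nu=1$ and $\lambda$ large, and to all nearby odd data.

*2.* Part 2 applies to $P=a^{2k+1}+b^m$ for $2\le m\le2k$. The thickness then grows like $(T-t)^{-1+(2k+1)/(2km)}$. Viscosity therefore allows infinitely many separation rates, with exponents arbitrarily close to $-1$.

*3.* All our results concern analytic data and small viscosity, or equivalently large amplitude. They do not cover the impulsively started cylinder of [21], and they make no claim about the Navier–Stokes equations.

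### 1.3. Ideas of the proofs and organisation of the paper

Write $\tau=T-t$. Energy estimates for (1.2) let a frequency $k$ grow at the rate $(\nu k^2)^{1/3}$, so analyticity has to be propagated. Since $D^2$ diffuses only along the fibres, we measure analyticity with vector fields that send fibres to fibres. These fields must degenerate as $\tau\to0$. For small $\nu$, the loss of derivatives can be absorbed provided they remain of size at least $\tau^{3/2}$.

We reach this size by completing $dx$ with a one-form, so that the resulting determinant satisfies $J\gtrsim\tau$. A nonnegative $C^2$ function obeys Glaeser's inequality $|\nabla J|^2\lesssim J$. Hence $1/J$ varies only on the scale $\tau^{1/2}$, which gives the exponent $3/2$. The construction does not use any blow-up profile, and this is why one estimate covers all the singularities above. We apply the analytic norm to every derivative of $x$, and all of them stay bounded.

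The Lagrangian formulation and the use of normal forms come from [20, 21], and the profiles from [3]. We borrow analytic spaces on sectors from [18], conormal derivatives from [15], analyticity along vector fields from [16], and shrinking radii from [2, 10]. The topological selection of finitely many parameters is classical in blow-up problems, see for example [1].

Section 2 contains the local theory and Section 3 the geometry. Theorem 1 is proved in Section 4, and Theorems 2 and 3 in Section 5.

### Notations

We write $\nabla=\nabla_\xi$, $\sigma=\log Y$ and
$$
\partial=(\partial_1,\dots,\partial_{d+1})=(\nabla_X,Y\partial_Y),\qquad \Gamma=(\partial_t,\partial),\qquad \bar\nabla=(\partial,\partial_Y).
$$
Note that $[\partial_Y,Y\partial_Y]=\partial_Y$. The family $(\Gamma^\alpha g)_{|\alpha|\le k}$ is denoted by $\Gamma^{\le k}g$. The $C^k$ norms refer to the variables $(t,X,\sigma)$, in which $\Omega_r$ is a strip, while $L^2$ refers to $dX\,dY$. One has $\operatorname{div}D=0$, $Dx=0$, and
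$$
D=D^Y\partial_Y+D^X\cdot\nabla_X,\qquad D^Y=\det\nabla_Xx,\qquad D^X=-\operatorname{adj}(\nabla_Xx)\,\partial_Yx. \tag{1.3}
$$
Constants may depend on $U$ and $r$. They do not depend on $\nu$ unless we say so.

## 2. Local well-posedness and continuation

The first statement is a variant of the result of [18], uniform in $\nu$.

**Proposition 2.1.** *Let $0<\nu\le1$ and $\|u_0\|_{\mathcal E_r}\le M$, with $u_0\to u^E(0)$ at infinity. Let $u^E,f$ be holomorphic for $|t|<r$ and $|\operatorname{Im}x|<r$, with $|u^E|+\nu^{-1}|f|\le M$. There are $t_0,r',C>0$, depending only on $r$ and $M$, and a solution that is holomorphic for $0<|t|<3t_0$, $|\arg t|<r$, with $\mathcal E_{r'}$ norm at most $C$. Analytic solutions are unique.*

*Proof.* **Step 1** *The heat semigroup.* Let $g\in\mathcal B_{r'}$ with $r'\le r$, and let $y$ lie on the ray $\arg y=\varphi$. Rotate the integral defining the Dirichlet semigroup $e^{\nu t\partial_y^2}g$ onto this ray. It becomes the convolution of the odd extension of $g$ with the heat kernel at the complex time $\nu te^{-2i\varphi}$, whose argument is at most $3/4$ in modulus.

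This kernel is dominated by a real Gaussian of bounded mass, and convolution with a Gaussian preserves symmetric decreasing functions. Two derivatives commute with the convolution because $g|_{y=0}=0$. So the semigroup is bounded on $\mathcal B_{r'}$, uniformly in $\nu$ and $t$. The same holds for $\nu t\partial_y^2e^{\nu t\partial_y^2}$, which is a multiple of its commutator with $y\partial_y$. It is therefore also bounded for the norm
$$
N_{r'}(g)=\|(g,\nabla_xg,y\partial_yg)\|_{\mathcal B_{r'}}.
$$

**Step 2** *The nonlinear problem.* Write $u=L+g$ with
$$
L=(1-e^{-y})u^E+\tfrac12y^2e^{-y}(u^E-\nu^{-1}f).
$$
Then
$$
g_t-\nu g_{yy}=\mathcal N(g):=f+\nu L_{yy}-L_t-u\cdot\nabla_xu-\frac vy\,y\partial_yu,\qquad \frac vy=-\int_0^1\operatorname{div}_xu(x,sy)\,ds.
$$
The right-hand side vanishes at $y=0$ by the choice of $L$, and decays at infinity by the definition of $f$.

The nonlinear terms of $\partial_y^k\mathcal N$, $k\le2$, are products of $v/y$, of the $\partial_y^ju$ with $j\le2$, and of first derivatives of the latter along $\nabla_x$ and $y\partial_y$. One more derivative of this kind produces terms that are linear in the second derivatives. Cauchy's inequality thus gives, on bounded sets and for $r'<r''\le3r/4$,
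$$
N_{r'}\big(\mathcal N(g)-\mathcal N(g')\big)\le\frac{C}{r''-r'}\,N_{r''}(g-g').
$$
Under this estimate, the abstract Cauchy–Kowalevski theorem [17, 18] gives a unique solution of Duhamel's formula, on a time interval that depends only on the constants. Every analytic solution satisfies this formula, because bounded solutions of the heat equation are unique. ∎

In particular, a solution that stays bounded in one space $\mathcal E_{r'}$ can be continued, and analytic solutions are holomorphic in $t$ near each positive time.

From now on we assume (H$_\varepsilon$) with $\varepsilon$ small, and $t_0\le T_0/4$. Let $x^E(t,X)$ be the flow of $u^E$. We decompose $x=x^0+\tilde x$, with
$$
x^0=X+tu_0+(1-e^{-Y})\big(x^E-X-tu^E(0,X)\big).
$$
On a fixed complex neighbourhood of $[0,T_0+1]$ and a fixed $\Omega_{r'}$, one has $x^0-x^U=O(\varepsilon)$ and $\sum_{k\le2}|\partial_Y^k(x^0-x^E)|_{r'}\le C$. Let $D^0$ be the field associated with $x^0$, and set
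$$
u^0=x^0_t,\quad \omega^0=D^0u^0,\quad \tilde D=D-D^0,\quad w=\tilde x_t,\quad q=Dx_t-\omega^0.
$$
Equation (1.2) becomes
$$
w_t=\nu\big(Dq+\tilde D\omega^0+\mathsf F\big),\qquad q=Dw+\tilde Du^0,\qquad w|_{Y=0}=0, \tag{2.1}
$$
where $\mathsf F=D^0\omega^0+\nu^{-1}\big(f(t,x)-f(t,x^E)+e^{-Y}f(t,x^E)\big)$.

**Lemma 2.2.** *If the solution exists on $[0,t_1]$, then $\tilde x,\partial_Y\tilde x,q,\partial_Yq$ are holomorphic for $t$ near $[t_0,t_1]$, and bounded there for some norm $|\cdot|_{r'}$. After reducing $t_0$ and $r'$ independently of $\nu$, one has for $|t|<3t_0$ and $|\arg t|<r$:*
$$
|\tilde x|_{r'}+|w|_{r'}\le C\nu,\qquad |\partial_Y\tilde x|\le C\min(1,\nu/|Y|). \tag{2.2}
$$

*Proof.* In the variables $(x,\log y)$ the velocity is $(u,v/y)$. It is bounded and holomorphic in a strip. Hence $x-X$ and $\log(y/Y)$ are bounded and holomorphic in a smaller strip, and so is $\partial_Yy$. Gronwall's lemma applied to
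$$
\partial_t\partial_Yx=\nabla_xu\,\partial_Yx+u_y\,\partial_Yy,\qquad \tilde x_{tt}=\nu u_{yy}+f(t,x)-f(t,x^E)+e^{-Y}f(t,x^E)
$$
bounds $|\partial_Y\tilde x|_{r'}$, $\nu^{-1}|\tilde x|_{r'}$ and $\nu^{-1}|w|_{r'}$. The constants are uniform on the sector of Proposition 2.1, where Cauchy's inequality also gives $|Y\partial_Y\tilde x|\le C\nu$. The claims on $q$ follow from $q=u_y(t,x,y)-\omega^0$. ∎

Since $Dy=1$, an analytic solution has no critical point. The height of a particle is the time that the flow of $D$ takes to reach it from the wall. The next lemma bounds such times.

**Lemma 2.3.** *Consider a $C^1$-compact family of maps $x$ with no critical point in a compact set $\mathcal K$. For all maps that are $C^1$-close to this family, the total time spent in $\mathcal K$ by the flow of $D$ on one fibre is bounded by a constant.*

*Proof.* Cover $\mathcal K$ by finitely many boxes, in each of which some $d\times d$ block of $\nabla x$ is invertible and almost constant. In such a box the fibre is a graph over a subset of the remaining coordinate. The derivative of that coordinate along $D$ is, up to sign, the determinant of the block. ∎

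**Lemma 2.4.** *Assume that, on a time interval, $x-X$ is bounded on some $\Omega_{r'}$ and that the norms $|\cdot|_{r'}$ of $x_t-u^E(t,x)$, $Dx_t$ and $D^2x_t$ are bounded. Assume also that, at real points, $|D|\ge c$ and*
$$
|\nabla_Xx-I|\le1/4\quad\text{for }Y\notin(Y_-,Y_+). \tag{2.3}
$$
*Then $u$ is bounded in some $\mathcal E_{r''}$, with constants that depend only on these bounds.*

*Proof.* For $Y\notin(Y_-,Y_+)$, the functions $(x,Y)$ are holomorphic coordinates in a uniform strip, and in these coordinates $\partial_Yy=1/D^Y$. In between, $y(\xi)=s+y(e^{-sD}\xi)$, and by Lemma 2.3 a bounded time $s$ suffices to reach $\{Y<Y_-\}$. Thus $\log(y/Y)$ is bounded and holomorphic in a uniform strip.

The map $(X,\sigma)\mapsto(x,\log y)$ has Jacobian $Y/y\approx1$, so its inverse is also holomorphic in a uniform strip, with $|Y|\approx|y|$. The three functions of the statement are $u-u^E$, $u_y$ and $u_{yy}$, and it remains to compose them with this inverse. ∎

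## 3. Geometry of the characteristics near the critical time

### 3.1. Completing $dx$ into a basis

**Definition 3.1.** Let $t_0<t_1<T\le T_0+1$ and $\tau=T-t$. A *$K$-gauge* for $x$ on $[t_0,t_1]$, with horizon $T$, consists of a row vector $\vartheta(t,\xi)\in\mathbb R^{d+1}$ and a constant matrix $Q$ with the following properties. First, $\vartheta=\vartheta_0:=(0,\dots,0,1)$ for $|\sigma|\ge K$, and
$$
\|\vartheta\|_{C^2}+\|\partial x\|_{C^2}+|Q|+|Q^{-1}|\le K.
$$
Second, $J=\det\binom{\partial x}{\vartheta}$ and $A=Q\binom{\partial x}{\vartheta}$ satisfy
$$
J\ge\frac\tau K,\qquad \operatorname{Sym}(A_tA^{-1})\ge-\frac5{4\tau}-K. \tag{3.1}
$$

If $\theta$ is a one-form and $\vartheta_j=\theta(\partial_j)/Y$, then $J=\theta(D)$. The form $dY$ corresponds to $\vartheta_0$.

**Lemma 3.2.** *Let $U$ be transversal or symmetric. There are $\varepsilon_1,K>0$ such that the following holds. Let $\|x-x^U\|_{C^5}\le\varepsilon_1$ on $[t_0,T_0+1]\times\mathcal H$, with $x$ odd in the symmetric case. Then the first critical time $T$ of $x$ satisfies $|T-T_0|\le C\varepsilon'$, where $\varepsilon'$ is the $C^5$ distance on $\{Y_-\le Y\le Y_+\}$. Moreover $x$ has a $K$-gauge with horizon $T$ on every $[t_0,t_1]$ with $t_1<T$.*

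*Proof.* **Step 1** *A form near $\Sigma$.* We construct a time-independent form $\theta^1$ on a fixed neighbourhood of $\Sigma$, bounded in $C^2$, such that
$$
\theta^1(D)\ge0\ \text{ at }t=T,\qquad \partial_t\theta^1(D)\le-c\ \text{ for }t\text{ near }T_0. \tag{3.2}
$$
In addition, given $\eta>0$, we shall have $\theta^1(D)\ge c_\eta>0$ at time $T$ at distance at least $\eta$ from $\Sigma$, if $\varepsilon_1$ is small.

Let $U$ be transversal and $\xi_0\in\Sigma$. At $(T_0,\xi_0)$ the matrix $\nabla x^U$ has rank $d-1$, since otherwise $D$ would vanish to second order. As $Dx=0$, near this point $D$ lies in a plane close to a fixed one. So two fixed linear combinations $D_1,D_2$ of its components satisfy $|D_1|+|D_2|\approx|D|$.

For $x^U$, the matrix $\nabla(D_1,D_2)$ cannot have rank two at $(T_0,\xi_0)$, because the zero would persist to earlier times. By transversality we can then choose the combinations so that, at this point,
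$$
\nabla D_1=0,\qquad \partial_tD_1=-1,\qquad \nabla D_2\ne0,\qquad \partial_tD_2=0.
$$
By the implicit function theorem, each nearby critical point of $x$ or of $x^U$ lies within $C\varepsilon'$ of a critical point of the other map. Away from $\{T_0\}\times\Sigma$ there is no critical point before time $T_0+c$. This proves $|T-T_0|\le C\varepsilon'$.

Near $\xi_0$ use the coordinate $b=D_2(T,\cdot)$ and linear coordinates $s\in\mathbb R^d$. Write
$$
D_1(T,\cdot)=g(s)+b\,m(s,b).
$$
The function $m$ is small, and bounded in $C^2$. We claim that $g\ge0$. If $g(s)<0$, follow backwards in time the curve on which $s$ is fixed and $D_2=0$. Along it $\frac d{dt}D_1\le-\frac12$, so $D_1$ vanishes at a time before $T$. This contradicts the definition of $T$.

Define the form by $\theta^1(D)=D_1+(b-m)D_2$. At time $T$ this equals $g+b^2\gtrsim|D|^2$, and its time derivative is at most $-1/2$. These conditions are convex, so a partition of unity gives $\theta^1$ near all of $\Sigma$.

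Now let $U$ be symmetric, and take $\theta^1=dY$, so that $\theta^1(D)=x_X$. On the axis $D=x_X\partial_Y$, hence $x_X\ge0$ there up to the first critical time. Applied to $x^U$, this shows that $U_X$ has a nondegenerate local minimum $-1/T_0$ at $(0,Y_0)$. The bound on $T-T_0$, the second inequality in (3.2) and the lower bound $c_\eta$ follow. Finally, $x_X$ is even in $X$ and $x_{XXX}>0$ near $\Sigma$, so $x_X(T,X,Y)\ge x_X(T,0,Y)\ge0$.

**Step 2** *Gluing.* Let $\mathcal O_\eta=\{|t-T_0|<\eta,\ \operatorname{dist}(\xi,\Sigma)<\eta\}$. Let $\theta^2$ be the Euclidean dual of the field $D$ of $x^U$, interpolated with $dY$ outside $[Y_-,Y_+]$. Set $\theta=\chi\theta^1+(1-\chi)\theta^2$, where the cutoff $\chi$ equals $1$ on $\mathcal O_\eta$ and is supported in $\mathcal O_{2\eta}$.

If $\varepsilon_1$ is small in terms of $\eta$, then $J\ge c_\eta$ outside $\mathcal O_\eta$ for $t\le T$. So (3.1) holds there for $K$ large.

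**Step 3** *The inequalities in $\mathcal O_\eta$.* Here $\theta=\theta^1$, and the constants do not depend on $\eta$. By (3.2),
$$
J\ge-\tau J_t-C\tau^2\ge c\tau,\qquad J_t/J\ge-1/\tau-C.
$$
Rotate the tangential axes so that $\partial x_1^U=0$ on $\{T_0\}\times\Sigma$. The first row of $M=\binom{\partial x}{\vartheta}$ is then $O(\eta)$. By Cramer's rule, the first column of $M_tM^{-1}$ is $O(1/\tau)$ and the other columns are $O(\eta/\tau)$. The trace of this matrix is $J_t/J$, so its first diagonal entry is at least $-(1+C\eta)/\tau-C$.

Conjugation by $\operatorname{diag}(1,\eta^{1/2},\dots,\eta^{1/2})$ keeps this entry and makes all the others $O(\eta^{1/2}/\tau)$. Let $Q$ be the product of this diagonal matrix and the rotation. Then (3.1) holds for $\eta$ small. ∎

### 3.2. Generic singularity for the characteristics

**Lemma 3.3.** *Let $d=2$. If $U$ is generic, every smooth map that is $C^5$-close to $x^U$ has a generic first singularity. Generic shapes are open and dense among shapes with a given $U_\infty$.*

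*Proof.* **Step 1** *Openness.* A small perturbation moves $\mathcal S$ slightly in $C^2$ near its first point, and creates no early critical point elsewhere. The conditions of Definition 1.3 therefore persist.

**Step 2** *Creating a critical point.* Let $U$ be any shape. Since $(U-U_\infty)^\sharp$ is decreasing and square integrable, $|\partial U(0,L)|=o(L^{-1/2})$ as $L\to\infty$. For $\psi\in\mathcal B_r$, the function $\psi(X,Y/L)$ has norm $O(L^{1/2})$. So after an arbitrarily small perturbation, the only nonzero entry of $\nabla U(0,L)$ is $\partial_{X_1}U_1<0$.

Then $\nabla x^U(t_1,0,L)$ has rank one at some time $t_1$. A small change of the second derivatives makes the Hessian of $x^U_1$ nondegenerate on the kernel. This critical point persists under perturbation, so $T_0<t_1+1$ for all nearby shapes. Their critical points before time $t_1+1$ lie in a fixed compact subset of $\{t>0,\ Y>0\}$.

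**Step 3** *Transversality.* Add to $U$ a field equal to $Ye^{-Y}$ times a polynomial of degree at most $7$ in $(\cos X_i,\sin X_i,Y)$. This finite-dimensional family realises arbitrary $3$-jets at any two distinct points. By Sard's theorem, for almost every member, the spatial jet of $x^U$ is transversal to any given finite collection of strata, as a function of the four variables $(t,\xi)$. The same holds for pairs of jets, as functions of the seven variables $(t,\xi,\xi')$. It remains to count codimensions.

The condition $\nabla x=0$ has codimension $6$, so it is avoided. Rank one has codimension $2$, and transversality to this stratum is the first condition of Definition 1.3.

A point of $\mathcal S$ is critical for $t|_{\mathcal S}$ when the Hessian of $\ell\cdot x$, restricted to $\ker\nabla x\times\mathbb R^3$, has rank at most one. This adds two conditions. If this Hessian vanishes on $\ker\nabla x$, the total codimension is $5$, so this case is avoided.

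In the remaining case, the splitting lemma gives $\ell\cdot x=g(t,z,a)\pm b^2$, where $z$ is the other component of $x$. The critical point of $t|_{\mathcal S}$ is degenerate exactly when $g_{aaa}g_{azz}=g_{aaz}^2$. This is a fifth condition, so it is avoided too. Finally, two critical points of $t|_{\mathcal S}$ at the same time require $8>7$ conditions. ∎

## 4. Regularity of the characteristics up to separation

### 4.1. Adapted vector fields and norms

In Subsections 4.1 and 4.2 we assume that the solution exists on $[0,t_1]$, and that $x$ has a $K$-gauge on $[t_0,t_1]$. Constants may depend on $K$, but not on $t_1$ or $T$.

We first replace $\vartheta$ by $\vartheta_0+e^{\delta\tau\Delta_{X,\sigma}}(\vartheta-\vartheta_0)$. This changes $\vartheta$ by $O(\delta\tau)$ and $\vartheta_t$ by $O(\delta^{1/2})$. For a small fixed $\delta$, the new quantities satisfy
$$
J\ge\frac{\tau}{2K},\qquad \operatorname{Sym}(A_tA^{-1})\ge-\frac4{3\tau}-K.
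$$
Moreover $\vartheta$, $\vartheta_t$, $\bar\nabla\vartheta$ and $\bar\nabla\partial\vartheta$ are bounded and holomorphic in a strip of width $\tau^{1/2}$. For the derivative $\partial_Y=e^{-\sigma}\partial_\sigma$ we used the Gaussian decay in $\sigma$.

Define
$$
\rho=\tau^{3/2}e^{-Kt},\qquad \zeta=\rho A^{-1},\qquad Z_i=\sum_j\zeta_{ji}\partial_j\quad(1\le i\le d+1).
$$
The functions $Z_ix$ do not depend on $\xi$. So the flow of $Z_i$ preserves $dx_1\wedge\dots\wedge dx_d$, which is, up to sign, the contraction of the volume form with $D$. This gives the first identity below. The second follows by differentiating $\zeta$:
$$
[D,Z_i]=(\operatorname{div}Z_i)D,\qquad [\partial_t,Z_i]=-\sum_jG_{ji}Z_j. \tag{4.1}
$$
Here $G=(\frac3{2\tau}+K)I+A_tA^{-1}$, so that $\operatorname{Sym}G\ge\frac1{6\tau}$.

For a word $I=i_1\dots i_n$ let $Z_I=Z_{i_1}\cdots Z_{i_n}$, and let $|Z^ng|^2=\sum_{|I|=n}|Z_Ig|^2$. Given $0<\kappa<1$ and an integer $n_0$, set $m_0=1$ and
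$$
m_{n+1}=\frac{\kappa\,m_n}{n+1}\quad(n<n_0),\qquad m_{n+1}=\frac{\kappa\,m_n}{(n+1)^{3/2}}\quad(n\ge n_0).
$$
We use a pointwise norm and a family of Hilbert norms:
$$
[\![g]\!]=\sum_nm_n|Z^ng|,\qquad \|g\|_s^2=\sum_n(n+1)^sm_n^2\|Z^ng\|_{L^2}^2.
$$
The scalar products are $\langle\cdot,\cdot\rangle_s$, and we omit the index $s=0$. Since $n_0$ is finite, Lemma 2.2 shows that all the series below converge uniformly on $[t_0,t_1]$. No constant will depend on $n_0$.

One has $\binom nlm_n\le m_lm_{n-l}$ and $m_{n+1}\le\kappa m_n$. Leibniz's rule therefore gives
$$
[\![gh]\!]\le[\![g]\!][\![h]\!],\qquad \|gh\|_s\le\sup[\![g]\!]\,\|h\|_s\ \ (s\le0),\qquad [\![g]\!]\le|g|+C\kappa[\![\zeta]\!][\![\partial g]\!]. \tag{4.2}
$$
Expansion in Taylor series gives a composition rule.

**(C)** Let $F$ be holomorphic on the polydisc of radius $\varrho$ centred at $g(\xi)$, and assume $[\![g_i]\!]-|g_i|\le\varrho/2$ at $\xi$ for each $i$. Then $[\![F(g)]\!]\le C\sup|F|$ at $\xi$, with an absolute constant.

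In particular, when $\kappa[\![\zeta]\!]\ll\varrho$, this rule controls the bracket of any function that is holomorphic in a strip of width $\varrho$.

Our bootstrap assumption of order $m$, with constant $\Lambda_m$, is
$$
[\![\Gamma^\beta\tilde x]\!]\le\Lambda_m\nu^{1/2},\qquad [\![\partial_Y\Gamma^\beta\tilde x]\!]\le\Lambda_m\qquad\text{on }\mathcal H,\text{ for }|\beta|\le m. \tag{B$_m$}
$$
By (2.2) and (C), we can fix $\Lambda$ so that (B$_{13}$) holds at time $t_0$ with constant $\Lambda/4$ whenever $\kappa[\![\zeta]\!]$ is small. Below, (B$_{13}$) is always meant with the constant $\Lambda$.

**Lemma 4.1.** *Assume that (B$_{13}$) holds at time $t$, or that $t=t_0$. For $\kappa$ small, and with $C$ independent of $\kappa$,*
$$
[\![\zeta]\!]\le C\tau^{1/2},\qquad [\![\bar\nabla\zeta]\!]\le C,\qquad [\![\bar\nabla\partial\zeta]\!]\le C\tau^{-1/2},\qquad [\![G]\!]-|G|\le\frac{C\kappa}\tau.
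$$
*Moreover*
$$
\partial_Y=\mathsf e_0D+\sum_{j\ge1}\mathsf e_j\partial_j,\qquad [\![\mathsf e_j]\!]\le C. \tag{4.3}
$$
*The coefficient $\mathsf e_0$ depends only on $Y$ and $\nabla_Xx$. The others depend in addition, affinely, on $\partial_Yx$.*

*Proof.* Cramer's rule gives $|\zeta|\le C_1\tau^{1/2}$. The brackets are continuous and increasing in $\kappa$. So it is enough to assume $\sup[\![\zeta]\!]\le2C_1\tau^{1/2}$ and to improve this bound.

Under this assumption, (C) and (B$_{13}$) bound the brackets of $A$, $\bar\nabla A$, $\bar\nabla\partial A$, $A_t$ and $\tau^{1/2}\partial A_t$. Since $J\ge0$ on $\mathbb T^d\times\mathbb R$ and $|\partial^2J|\le C$, Taylor's formula gives $|\partial J|\le CJ^{1/2}$. Since also $|\partial_YJ|\le C$ and $J=1$ at the wall, we get $|\bar\nabla J|\le CJ^{1/2}$. We apply the last inequality of (4.2) twice, with $\tau\le CJ$, and obtain
$$
[\![\bar\nabla J]\!]\le CJ^{1/2},\qquad [\![J]\!]-J\le C\kappa J.
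$$
By (C) and Leibniz's rule,
$$
[\![J^{-1}]\!]\le CJ^{-1},\qquad [\![\bar\nabla J^{-1}]\!]\le CJ^{-3/2},\qquad [\![\bar\nabla\partial J^{-1}]\!]\le CJ^{-2}.
$$
Cramer's rule now gives the bounds on the derivatives of $\zeta$, and also $[\![\partial G]\!]\le C\tau^{-3/2}$. Then (4.2) gives the bound on $G$, and the improvement $[\![\zeta]\!]\le(C_1+C\kappa)\tau^{1/2}$.

For (4.3), write
$$
\Big((D^Y)^2+\frac Y{1+Y}\Big)\partial_Y=D^YD-D^YD^X\cdot\nabla_X+\frac1{1+Y}\,\partial_{d+1}.
$$
The factor on the left is bounded below because $|D^Y-1|\le CY$, and (C) applies to its inverse. ∎

**Lemma 4.2.** *Under the same assumptions, the following estimates hold for $\kappa$ small. For $s\in\{0,-1\}$,*
$$
\partial_t[\![g]\!]\le[\![g_t]\!],\qquad \frac d{dt}\|g\|_s^2+\frac1{6\tau}\big(\|g\|_{s+1}^2-\|g\|_s^2\big)\le2\langle g,g_t\rangle_s. \tag{4.4}
$$
*If $h$ vanishes at the wall,*
$$
|\langle Dg,h\rangle+\langle g,Dh\rangle|\le\|g\|\Big(\frac18\|Dh\|+C\tau^{-1/2}\|h\|\Big). \tag{4.5}
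$$
*Finally,*
$$
\|\partial g\|_{-2}\le C\kappa^{-1}\tau^{-3/2}\|g\|_1, \tag{4.6}
$$
$$
\sup[\![g]\!]\le C\nu^{-1/4}\|\Gamma^{\le3}g\|+C\nu^{1/4}\|\bar\nabla\Gamma^{\le3}g\|. \tag{4.7}
$$

*Proof.* **Step 1** *Time derivative.* By (4.1),
$$
\partial_tZ_Ig=Z_Ig_t-\sum_{k,j}Z_{i_1}\cdots Z_{i_{k-1}}\big(G_{ji_k}Z_jZ_{i_{k+1}}\cdots Z_{i_n}g\big).
$$
The terms in which $G$ is not differentiated define an operator on tensors of order $n$, whose symmetric part is at least $n/(6\tau)$. There are $\binom n{l+1}$ terms with $l\ge1$ derivatives on $G$, and $\binom n{l+1}m_n\le(n-l)m_lm_{n-l}$. With $g_n=m_n|Z^ng|$, this gives
$$
\frac12\partial_tg_n^2\le m_n^2\,Z^ng\cdot Z^ng_t-\frac n{6\tau}g_n^2+g_n\sum_{l\ge1}m_l|Z^lG|\,(n-l)g_{n-l}.
$$
By Lemma 4.1, $\sum_{l\ge1}m_l|Z^lG|\le1/(12\tau)$. Dividing by $g_n$ and summing gives the first part of (4.4). For the second part, set $a_n=n(n+1)^s$. Then $(n-l)(n+1)^s\le(a_na_{n-l})^{1/2}$, and we apply Young's convolution inequality.

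**Step 2** *Spatial commutators.* Consider families $\mathbf F=(\mathbf F_I)$ indexed by words, with the product
$$
(\mathbf F*\mathbf F')_I=\sum_{I'\subset I}\mathbf F_{I'}\mathbf F'_{I\setminus I'},
$$
where $I'$ runs over the subsequences of $I$. With the weighted $\ell^1$ norm $|\cdot|_*$ that defines $[\![\cdot]\!]$, they form a commutative Banach algebra. It acts on the corresponding $\ell^2$ space. Write $\mathbf Zg=(Z_Ig)_I$. Removing a last letter, $\mathbf F\mapsto(\mathbf F_{Ii})_I$, is a derivation of this algebra, and it sends $\mathbf Zg$ to $\mathbf ZZ_ig$.

Let $W$ be a column of vector fields with $[W,Z_i]=c_iW$. Define $\mathbf K$ by $\mathbf K_\emptyset=1$ and $\mathbf K_{Ii}=(\mathbf K*\mathbf Zc_i)_I$. Induction on the length of words gives
$$
W\mathbf Zg=\mathbf K*\mathbf Z(Wg),\qquad |\mathbf K-1|_*\le C\kappa[\![c]\!]\,|\mathbf K|_*. \tag{4.8}
$$
This applies to $W=\partial$, where $c$ consists of the entries of $\partial\zeta$. It also applies to $W=D$, where $c_i=\operatorname{div}Z_i=\sum_j\partial_j\zeta_{ji}+\zeta_{d+1,i}$. In both cases $|\mathbf K-1|_*\le C\kappa$.

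In the second case, we apply $D$ to the recursion and find
$$
|D\mathbf K|_*\le C\kappa\big(|D\mathbf K|_*+[\![Dc]\!]\big).
$$
Hence $|D\mathbf K|_*+|D\mathbf K^{-1}|_*\le C\tau^{-1/2}$. Now
$$
\mathbf Z(Dg)=D(\mathbf K^{-1}*\mathbf Zg)-D\mathbf K^{-1}*\mathbf Zg.
$$
Take the scalar product with $\mathbf Zh$ and integrate by parts. There is no boundary term, since the $Z_i$ are tangent to the wall. Using $D\mathbf Zh=\mathbf K*\mathbf Z(Dh)$, we obtain (4.5).

**Step 3** *Loss of a derivative and embedding.* Estimate (4.6) follows from $\partial_j=\rho^{-1}\sum_iA_{ij}Z_i$ and $m_n\le\kappa^{-1}(n+1)^{3/2}m_{n+1}$.

By (4.8) and (4.3), the scalar function $[\![g]\!]$ satisfies $|\partial[\![g]\!]|\le C[\![\partial g]\!]$ and $|\partial_Y[\![g]\!]|\le C[\![\bar\nabla g]\!]$. Use the embedding $W^{1,1}\subset L^\infty$ in each $X_i$, and then in $Y$ on an interval of length $\nu^{1/2}$. This gives
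$$
\sup[\![g]\!]\le C\sum_{|\alpha|\le d}\Big(\nu^{-1/4}\big\|[\![\partial^\alpha g]\!]\big\|_{L^2}+\nu^{1/4}\big\|[\![\bar\nabla\partial^\alpha g]\!]\big\|_{L^2}\Big).
$$
Since $m_{n+1}\le m_n/(n+1)$, the Cauchy–Schwarz inequality gives $\|[\![h]\!]\|_{L^2}\le C(\|h\|+\|\partial h\|)$. This proves (4.7). ∎

We now fix $\kappa$ so that Lemmas 4.1 and 4.2 hold.

### 4.2. Energy estimates

**Proposition 4.3.** *There is $\nu_0(K)>0$ such that, for $\nu\le\nu_0$ and every $\beta$, one has on $[t_0,t_1]$*
$$
\|\Gamma^\beta\tilde x\|\le C_\beta\nu,\qquad [\![\Gamma^\beta\tilde x]\!]\le C_\beta\nu^{3/4},\qquad [\![\partial_Y\Gamma^\beta\tilde x]\!]+[\![q]\!]+\|q\|\le C_\beta.
$$

*Proof.* In Steps 1 to 3 we fix $k$, and assume (B$_{13}$) and (B$_m$) for some $m\ge k/2+3$. Constants $C_k$ may depend on $k$ and $\Lambda_m$. Constants $C$ may not, which is why $\nu_0$ will be independent of $k$. Set
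$$
\mathsf W_k=\|\Gamma^{\le k}w\|,\quad \mathsf V_k=\|D\Gamma^{\le k}w\|,\quad \mathsf X_k=\|\bar\nabla\Gamma^{\le k}\tilde x\|,\quad \mathsf Q_k=\|\Gamma^{\le k}q\|.
$$
Quantities with index $-1$ are zero.

**Step 1** *The commuted equations.* For $|\alpha|\le k$, write (2.1) as
$$
\Gamma^\alpha w_t=\nu D\Gamma^\alpha q+\nu S_\alpha,\qquad \Gamma^\alpha q=D\Gamma^\alpha w+R_\alpha, \tag{4.9}
$$
where
$$
R_\alpha=[\Gamma^\alpha,D]w+\Gamma^\alpha(\tilde Du^0),\qquad S_\alpha=[\Gamma^\alpha,D]q+\Gamma^\alpha(\tilde D\omega^0+\mathsf F).
$$
For $|\beta|\le k/2$, assumption (B$_m$) gives
$$
[\![\bar\nabla\Gamma^\beta\tilde x]\!]+[\![\bar\nabla\Gamma^\beta w]\!]+\nu^{1/2}[\![\bar\nabla\Gamma^\beta q]\!]\le C_k. \tag{4.10}
$$
For $\partial_Yq$ we used (4.3) and $Dq=\nu^{-1}w_t-\tilde D\omega^0-\mathsf F$.

In each product below, we put the factor coming from $\tilde x$, $w$ or $q$ that carries the most derivatives in the norm $\|\cdot\|$. The other factors are bounded by (4.10) or (C).

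Each term of $R_\alpha$ contains a factor $\nabla\Gamma^\gamma\tilde x$ with $\gamma\le\alpha$, or $\nabla\Gamma^\gamma w$ with $\gamma<\alpha$. When $\gamma=\alpha$, no other factor is differentiated. Using (4.3) for $\partial_Y\Gamma^\gamma w$, we obtain
$$
\|R_\alpha\|\le C\|\bar\nabla\Gamma^\alpha\tilde x\|+C_k(\mathsf X_{k-1}+\mathsf V_{k-1}+\mathsf W_k),\qquad \mathsf Q_k\le C_k(\mathsf V_k+\mathsf X_k+\mathsf W_k). \tag{4.11}
$$
The mean value formula for $f(t,x)-f(t,x^E)$ and rule (C) give $\|\Gamma^\alpha\mathsf F\|\le C_k(1+\|\Gamma^{\le k}\tilde x\|)$. Therefore
$$
\|S_\alpha\|\le C_k\Big(1+\|\Gamma^{\le k}\tilde x\|+\nu^{-1/2}\mathsf X_k+\sum_{\gamma<\alpha}\|\bar\nabla\Gamma^\gamma q\|\Big).
$$
For $|\gamma|<k$, (4.3) and (4.9) give $\|\bar\nabla\Gamma^\gamma q\|\le C(\mathsf Q_k+\nu^{-1}\mathsf W_k+\|S_\gamma\|)$. By induction on $|\alpha|$,
$$
\|S_\alpha\|+\|\bar\nabla\Gamma^{\le k-1}q\|\le C_k\big(1+\|\Gamma^{\le k}\tilde x\|+\nu^{-1/2}\mathsf X_k+\mathsf Q_k+\nu^{-1}\mathsf W_k\big). \tag{4.12}
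$$

**Step 2** *The energy inequality.* From (4.4), (4.5) and (4.9),
$$
\begin{aligned}
\frac d{dt}\big(\tau^{1/2}\|\Gamma^\alpha w\|^2\big)&+\frac16\tau^{-1/2}\|\Gamma^\alpha w\|_1^2+\nu\tau^{1/2}\|D\Gamma^\alpha w\|^2\\
&\le C\nu\tau^{1/2}\|R_\alpha\|^2+C\nu\tau^{-1/2}\|\Gamma^\alpha w\|^2+2\nu\tau^{1/2}\|S_\alpha\|\,\mathsf W_k.
\end{aligned} \tag{4.13}
$$
The first term on the right contains $g_\alpha=\bar\nabla\Gamma^\alpha\tilde x$, which has one derivative too many. We have $\partial_tg_\alpha=\bar\nabla\Gamma^\alpha w$. Apply (4.4) with $s=-1$, then (4.3), the inequality $\langle g,h\rangle_{-1}\le\|g\|\|h\|_{-2}$, and (4.6). This gives
$$
\frac d{dt}\big(\tau^{3/2}\|g_\alpha\|_{-1}^2\big)+\frac1{12}\tau^{1/2}\|g_\alpha\|^2\le C\tau^{-1/2}\|\Gamma^\alpha w\|_1^2+C\tau^{3/2}\|g_\alpha\|_{-1}\|D\Gamma^\alpha w\|. \tag{4.14}
$$
The powers of $\tau$ in (4.13) and (4.14) match because $\rho\approx\tau^{3/2}$. Define
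$$
E_k=\tau^{1/2}\mathsf W_k^2+M\nu\tau^{3/2}\|\bar\nabla\Gamma^{\le k}\tilde x\|_{-1}^2,\qquad \mathcal D_k=\tau^{-1/2}\|\Gamma^{\le k}w\|_1^2+\nu\tau^{1/2}(\mathsf V_k^2+\mathsf X_k^2).
$$
Add $M\nu$ times (4.14) to (4.13). First choose $M$ large, to absorb the term $C\nu\tau^{1/2}\|g_\alpha\|^2$ that comes from (4.11). Then choose $\nu_0$ small, to absorb $CM\nu\tau^{-1/2}\|\Gamma^\alpha w\|_1^2$. Neither choice depends on $k$.

By (4.11) and (4.12), the remaining terms are bounded by
$$
C_k\Big(\mathcal D_{k-1}+E_k+E_k^{1/2}\mathcal D_k^{1/2}+\nu E_k^{1/2}\big(1+\|\Gamma^{\le k}\tilde x\|\big)\Big).
$$
Summing over $\alpha$, we obtain
$$
E_k'+c\mathcal D_k\le C_k\big(E_k+\mathcal D_{k-1}+\nu^2+\|\Gamma^{\le k}\tilde x\|^2\big).
$$
At time $t_0$, (2.2) gives $\|\Gamma^{\le k+1}\tilde x\|\le C_k\nu$ and $\mathsf X_{k+1}\le C_k\nu^{1/2}$. Moreover (4.4) implies $\frac d{dt}\|g\|\le\|g_t\|$, so
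$$
\|\Gamma^{\le k}\tilde x\|^2\le C_k\nu^2+C\int_{t_0}^tE_k.
$$
Gronwall's lemma, applied successively at the orders $0,1,\dots,k$, gives
$$
E_k+\int_{t_0}^t\mathcal D_k+\|\Gamma^{\le k}\tilde x\|^2\le C_k\nu^2. \tag{4.15}
$$

**Step 3** *Pointwise bounds.* By (4.15), (4.11) and the Cauchy–Schwarz inequality, $\int(\mathsf X_k+\mathsf Q_k)\,dt\le C_k\nu^{1/2}$. Since $\partial_t$ is one of the $\Gamma$, integration in time gives $\mathsf X_{k-1}+\mathsf Q_{k-1}\le C_k\nu^{1/2}$. Also $\mathsf W_{k-1}\le C_k\nu$. Then (4.12), at order $k-1$, gives $\|\bar\nabla\Gamma^{\le k-2}q\|\le C_k$. By (4.7),
$$
[\![\Gamma^{\le k-4}\tilde x]\!]\le C_k\nu^{3/4},\qquad [\![\Gamma^{\le k-5}q]\!]\le C_k\nu^{1/4}. \tag{4.16}
$$

It remains to bound $\partial_Y\tilde x$. By (4.3) and (2.1),
$$
\partial_t\partial_Y\tilde x=\mathsf e_0(q-\tilde Du^0)+\sum_{j\ge1}\mathsf e_j\partial_jw.
$$
In $\tilde Du^0$, formula (1.3) shows that $\partial_Y\tilde x$ is always multiplied by $\nabla_Xu^0$. Now $Y^{-1}\nabla_Xu^0$ is bounded and holomorphic, because $u^0$ vanishes at the wall. So $\tilde Du^0$ can be written in terms of $\partial\tilde x$ only, with at least one such factor in each term.

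The equation thus has the form $\partial_t\partial_Y\tilde x=a_0+a_1\partial_Y\tilde x$, and (4.16) gives $[\![\Gamma^{\le k-6}a_i]\!]\le C_k\nu^{1/4}$. By the first part of (4.4) and Gronwall's lemma,
$$
[\![\partial_Y\Gamma^\beta\tilde x]\!](t)\le[\![\partial_Y\Gamma^\beta\tilde x]\!](t_0)+C_k\nu^{1/4}\qquad(|\beta|\le k-6). \tag{4.17}
$$

**Step 4** *Conclusion.* Take $k=20$ and $m=13$. For $\nu_0$ small, (4.16) and (4.17) give (B$_{13}$) with constant $\Lambda/2$. By continuity, (B$_{13}$) holds on all of $[t_0,t_1]$.

For any $m\ge13$, Steps 1 to 3 with $k=2m-6$ show that (B$_m$) implies (B$_{2m-12}$) with some constant, and they need no further smallness. Since $2m-12>m$, the estimates hold at every order. ∎

**Corollary 4.4.** *Under the assumptions of Proposition 4.3, suppose that $T-t_1\ge c>0$. Then $u$ is bounded in some $\mathcal E_{r'}$ on $[0,t_1]$, with constants that depend only on $K$, $c$ and $\nu$.*

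*Proof.* Let $n_0\to\infty$, so that $m_n=\kappa^n/n!$, and indicate the radius by a subscript. Since $\rho$ is bounded below,
$$
[\![\partial g]\!]_{\kappa'}\le C(\kappa''-\kappa')^{-1}[\![g]\!]_{\kappa''}\qquad(\kappa'<\kappa''\le\kappa).
$$
Iterating, we get $|\partial^\alpha g|\le C^{|\alpha|}|\alpha|!\,[\![g]\!]_{\kappa/2}$ at each point. So $g$ extends holomorphically to a ball of fixed radius around each real point $(X,\sigma)$, and is bounded there by $C[\![g]\!]_{\kappa/2}(X,\sigma)$. Integrating over the centres gives $|g|_{r'}\le C(\sup[\![g]\!]+\|g\|)$.

Apply this to $\tilde x$, $w$, $w_t$ and $q$. Together with (1.2), this gives the holomorphic bounds required in Lemma 2.4. Moreover $|D|\gtrsim c$ by (3.1), and (2.3) holds because $x$ is close to $x^U$. ∎

### 4.3. Proof of Theorem 1

**Step 1** *Uniform bounds.* Let $T_*$ be the minimum of the maximal time and $T_0+1/2$. Consider the times $t_1\in[2t_0,T_*)$ such that $\|\tilde x\|_{C^5}\le\nu^{1/2}$ on $[t_0,t_1]$. They form a relatively closed interval, which contains $2t_0$ by (2.2).

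For such a $t_1$, extend $\tilde x$ to later times by Seeley's operator [19], which is linear and bounded on every $C^k$. Lemma 3.2 applies to the sum of $x^0$ and this extension. Its first critical time exceeds $t_1$, because analytic solutions have no critical point. So $x$ has a $K$-gauge on $[t_0,t_1]$, and $t_1\le T_0+C\varepsilon_1$. Proposition 4.3 improves the bound on $\tilde x$ to $C\nu^{3/4}$.

The interval is therefore all of $[2t_0,T_*)$. Hence $T_*$ is the maximal time, and every $\Gamma^\beta\tilde x$ is bounded on $[t_0,T_*)$.

**Step 2** *The maximal time is critical.* Now extend $\tilde x$ from $T_*$, and let $T\ge T_*$ be the first critical time of the extended map. If $T>T_*$, Corollary 4.4 bounds $u$ in one space $\mathcal E_{r'}$ up to $T_*$, and the solution can be continued. So $T=T_*$.

On compact subsets of $\{Y>0\}$, the bound $\|\Gamma^\beta\tilde x\|\le C_\beta\nu$ and Sobolev's embedding give $x-x^U=O(\varepsilon)$ in every $C^k$, for $t\ge t_0$. For $t\le t_0$ this follows from (2.2) and (1.2). The functions $u=x_t$, $u_y=q+\omega^0$ and $u_{yy}=\nu^{-1}(x_{tt}-f)$ are bounded. This proves part 2, and Lemma 3.2 then gives part 1.

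**Step 3** *Separation.* Let $(T,\xi_*)$ be critical. Near this point, $|D|\le C(\tau+|\xi-\xi_*|)$. Hence $u_y=Dx_t\to0$ along this particle. Moreover the flow of $D$ needs a time at least $c\log(1/\tau)-C$ to reach $\xi_*$ from the wall, so $y(t,\xi_*)\to\infty$. The last claim follows from $|\partial_t\log y|\le\|\operatorname{div}_xu\|_{L^\infty}$. ∎

## 5. Self-similar separation

### 5.1. Normal displacement

Consider a solution for which $x$ is smooth on $[0,T]\times\{Y>0\}$, satisfies (2.3), and has a single critical point $(T,\xi_*)$. Each fibre crosses $\{Y=Y_+\}$ exactly once, so $H$ is well defined.

Let $(a,b,z)$ be smooth, possibly time-dependent, coordinates that vanish at $(T,\xi_*)$. Here $z=x_2-x_2(t,\xi_*)$ if $d=2$, and $z$ is absent if $d=1$. Write $x_1=\phi(t,z)+F(t,z,a,b)$. We assume the coordinates oriented so that
$$
D=\mathsf h^{-1}(F_a\partial_b-F_b\partial_a),
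$$
where $\mathsf h>0$ is the density of $dX\,dY$. Let $h=\mathsf h(T,\xi_*)$.

**Lemma 5.1.** *Let $P$ be admissible and $\mu(t,z)\approx\tau+z^2$. Assume that*
$$
s^{-1-\alpha}F(t,z,s^\alpha a,s^\beta b)-\frac\mu sa-P(a,b)\to0\quad\text{in }C^1_{\rm loc}(\mathbb R^2) \tag{5.1}
$$
*as $s\to0$, uniformly for $0<\mu\le s$. Let $(a,b)$ be the coordinates of the particle located at $x_1=\phi+\mu^{1+\alpha}\mathcal X$ and $y=h\mu^{\beta-1}\mathcal Y$. Then, as $\mu\to0$,*
$$
(\mu^{-\alpha}a,\mu^{-\beta}b)\to\Phi_P^{-1}(\mathcal X,\mathcal Y),\qquad \mu^{1-\beta}H\to h\,\mathcal Y_P(\mathcal X),
$$
*locally uniformly. Moreover $H\le C\mu^{\beta-1}$ near $x(T,\xi_*)$, and $H$ is bounded away from this point.*

*Proof.* **Step 1** *Outside the core.* We estimate the time that a fibre spends in each region. By (2.3) and Lemma 2.3, it spends a bounded time in $\{Y\le Y_+\}$ outside any fixed neighbourhood of $\xi_*$.

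Let $\mathsf n=|a|^{1/\alpha}+|b|^{1/\beta}$. The functions $\lambda a+P$, $0\le\lambda\le1$, have no critical point in $\{1\le\mathsf n\le2\}$. The rescaling in (5.1) multiplies times by $s^{\beta-1}$. So by Lemma 2.3, the time spent in $\{s\le\mathsf n\le2s\}$ is at most $Cs^{\beta-1}$, for $\mu\le s\le s_0$. In the same way, the time spent in $\{\mathsf n\le\mu\}$ is at most $C\mu^{\beta-1}$.

Since $\beta<1$, we can sum over dyadic $s$. This gives the bounds on $H$. It also shows that the time spent outside $\{\mathsf n\le L\mu\}$ is at most $C(L\mu)^{\beta-1}+C$. The same argument for the function $a+P$ shows that the integrals defining $\Phi_P$ converge uniformly. So $\Phi_P$ is continuous and injective, hence a homeomorphism onto its image.

**Step 2** *The core.* Rescale with $s=\mu$, and let $\mathcal X$ stay bounded. Take a rectangle that contains $\{\mathsf n\le L\}$, and is so wide that the curves $\{a+P=\mathcal X\}$ cross it from bottom to top. Recall that $1+P_a\ge1$. By (5.1), for $\mu$ small the fibre meets this rectangle in a single graph over $b$, which converges to the curve $\{a+P=\mathcal X\}$. Along it,
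$$
dy=h\mu^{\beta-1}(1+o(1))\,\frac{db}{1+P_a}.
$$
Let $\mu\to0$, and then $L\to\infty$. This gives the limit of $H$, and shows that the rescaled characteristics converge locally uniformly to $\Phi_P$. They are continuous and injective, so their inverses converge too. ∎

### 5.2. Proof of Theorem 2

The statement on shapes is Lemma 3.3. By Theorem 1 and the same lemma, the smooth extension of $x$ has a generic first singularity $(T,\xi_*)$.

**Step 1** *Normal form.* Rotate the axes so that $\nabla x_1=0$ at this point, and regard $(t,z)$ as parameters. On the surface $\{t=T,\ z=0\}$, the Hessian of $x_1$ is nonzero by Definition 1.3. It is degenerate, since otherwise the critical point would persist for $t<T$. After changing the sign of the axes if needed, the splitting lemma gives
$$
x_1=g(t,z,a)+b^2,\qquad \mathcal S=\{b=0,\ g_a=0\}.
$$
At the critical point $g_a=g_{aa}=0$. Also $g_{az}=0$, because $T$ is the first critical time. The rank condition gives $g_{at}\ne0$, and we orient $a$ so that $g_{at}<0$. The minimum of $t|_{\mathcal S}$ is nondegenerate, so the Hessian of $g_a$ in $(a,z)$ is positive definite.

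A smooth family of functions of $a$, with $g_a=g_{aa}=0<g_{aaa}$ at one point, is reduced to a cubic polynomial by a smooth change of the variable $a$ depending on the parameters [9, Theorem 7.5.13]. Thus
$$
x_1=\phi(t,z)+\mu(t,z)a+a^3+b^2. \tag{5.2}
$$
Now $\mathcal S=\{b=0,\ \mu+3a^2=0\}$. So at $(T,0)$ one has $\mu=\mu_z=0$, $\mu_t=-c_1<0$ and $\mu_{zz}=2c_2>0$. Also $\phi_z=0$ there, since $\nabla x_1=0$.

**Step 2** *Asymptotics.* We orient $b$ as in Subsection 5.1. The left-hand side of (5.1) vanishes identically for $P=a^3+b^2$, $\alpha=1/2$ and $\beta=3/4$. Lemma 5.1 gives all the claims on $H$.

The velocity $u=x_t$ is a smooth function of $(t,z,a,b)$. Let $u^*$ be its value at $a=b=0$, and let $\mathbf e=-\partial_au(T,\xi_*)$. Differentiate (5.2) along the particles, and then in $a$. At the critical point this gives $\partial_au_1=\mu_t=-c_1$. For $a=O(\mu^{1/2})$ and $b=O(\mu^{3/4})$ one has
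$$
u=u^*-a\,\mathbf e+o(\mu^{1/2}).
$$
Lemma 5.1 gives $-\mu^{-1/2}a\to\Theta_P(\mathcal X,\mathcal Y)$, which ends the proof. ∎

### 5.3. Symmetric and degenerate profiles

*Proof of part 1 of Theorem 3.* By Theorem 1 and Step 1 of the proof of Lemma 3.2, the function $x_X(T,\cdot)$ is nonnegative, strictly convex and even in $X$ near $\Sigma$. So there is a single critical point $(0,Y_*)$. Since $x$ is smooth and odd, Taylor's formula gives
$$
x=X\Big(c_1\tau+c_2X^2+c_3(Y-Y_*)^2+O\big((\tau^{1/2}+|X|+|Y-Y_*|)^3\big)\Big)
$$
with $c_i>0$, and this expansion can be differentiated.

Let $a$ and $b$ be the positive multiples of $X$ and $Y-Y_*$ for which the leading part is $c\tau a+a^3+ab^2/4$. Then (5.1) holds with $\alpha=\beta=1/2$ and $\mu=c\tau$, and $u=x_t=-ca(1+o(1))$. We conclude by Lemma 5.1. ∎

Part 2 rests on the fact that any finite jet of the singularity can be prescribed.

**Proposition 5.2.** *Let $d=1$ and $u^E=0$. Let $U$ be a shape with $U_\infty=0$ such that, for some point $\xi_0$ and some integer $N\geq 1$,*
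$$
\nabla(X+U)(\xi_0)=0,\qquad 1+U_X\ge c\min(1,|\xi-\xi_0|)^N.
$$
*For all small $\nu$, there is a datum close to $U$ with the following properties. Its maximal time is $1$. The map $x$ is smooth on $[0,1]\times\{Y>0\}$, satisfies (2.3), and has $(1,\xi_0)$ as its only critical point. At this point $x_{tX}<0$, and $x(1,\cdot)$ has the same $N$-jet as $X+U$.*

*Proof.* Here $T_0=1$. Let $\operatorname{jet}$ denote the $N$-jet at $\xi_0$. Choose a linear map $\mathbf c\mapsto\psi_{\mathbf c}\in\mathcal B_r$ with $\operatorname{jet}\psi_{\mathbf c}=\mathbf c$. We take $u_0=U+\psi_{\mathbf c}$ with $|\mathbf c|\le\varepsilon$, where $\varepsilon$ is small and $\nu^{3/4}\ll\varepsilon$. Set $\tau=1-t$ and
$$
j(t,\mathbf c)=\inf_{s\le t,\ \xi}\ \frac{x_X(s,\xi)}{1-s}.
$$
By (2.2), $j\ge0.99$ on $[0,2t_0]$.

**Step 1** *Estimates while $j\ge0.9$.* Take $\vartheta=\vartheta_0$, so that $J=x_X$, and $Q=\operatorname{diag}(1,L)$. The only nonzero entries of $A_tA^{-1}$ are $J_t/J$ on the diagonal and an off-diagonal term $O(1/(L\tau))$. If $\|\tilde x\|_{C^5}\le\nu^{1/2}$, then $J_t\ge-1.1$, so $J_t/J\ge-11/(9\tau)$. For $L$ large, this is a gauge with horizon $1$.

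Proposition 4.3 improves the bound on $\tilde x$, and Corollary 4.4 continues the solution. So the solution exists, and satisfies the conclusions of both, as long as $t<1$ and $j\ge0.9$.

**Step 2** *Choice of $\mathbf c$.* Let $\chi$ be continuous with values in $[0,1]$, equal to $0$ below $0.92$ and to $1$ above $0.95$. Define
$$
\Psi(\mathbf c)=-\int_0^1\chi\big(j(t,\mathbf c)\big)\,(1-t)\operatorname{jet}x_{tt}\,dt,
$$
where the integrand is taken to be zero once $j$ has reached $0.9$. Then $|\Psi|\le C\nu^{3/4}\le\varepsilon$.

The map $\Psi$ is continuous. Indeed, let $\mathbf c_n\to\mathbf c$ and $t<1$. Let $t_n$ be the minimum of $t$ and the time at which $j(\cdot,\mathbf c_n)$ reaches $0.9$. By Corollary 4.4 and Proposition 2.1, the solutions are bounded in one space $\mathcal E_{r'}$ on $[0,t_n+\delta]$, with $\delta$ independent of $n$. Along any subsequence for which $t_n$ converges, compactness and uniqueness show that they converge locally to the solution for $\mathbf c$. Labels with $Y\notin(Y_-,Y_+)$ do not affect $\chi(j)$. So the integrands converge pointwise, and dominated convergence applies.

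By Brouwer's theorem, $\Psi$ has a fixed point $\mathbf c$.

**Step 3** *The solution reaches time $1$.* For this $\mathbf c$, suppose that $j\ge0.95$ up to a time $t\ge t_0$. The function
$$
\mathsf E:=x+\tau x_t-X-U=\psi_{\mathbf c}+\int_0^t(1-s)\,x_{ss}\,ds
$$
is $O(\varepsilon)$ in $C^{N+1}$ with respect to the space variables. Since $\mathbf c=\Psi(\mathbf c)$, only the times in $[t,1]$ contribute to its jet, which is therefore $O(\varepsilon\tau^2)$. Hence
$$
x_X=\tau+t(1+U_X)+O(\varepsilon)\big(\tau+\min(1,|\xi-\xi_0|)^N\big)\ge0.99\,\tau+c'\min(1,|\xi-\xi_0|)^N.
$$
By continuity, $j\ge0.99$ on $[0,1)$. Letting $t\to1$ gives $\operatorname{jet}\mathsf E=0$, and shows that $\xi_0$ is the only critical point. There $x_{tX}=-1+O(\varepsilon)$. The solution cannot be continued to a critical time, so its maximal time is $1$. ∎

*Proof of part 2 of Theorem 3.* Let $\xi_0=(0,1)$ and $(a,b)=\xi-\xi_0$. Choose an even $N$ with $N\alpha>1$, and define near $\xi_0$
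$$
U=-a+P(a,b)+\int_0^a(a'^2+b^2)^{N/2}da'.
$$
Then $1+U_X\ge|\xi-\xi_0|^N$. Extend $U$ periodically in $X$, keeping $U_X>-1$ away from $\xi_0$, and multiply it by a cutoff in $Y$. Convolve the result with a narrow Gaussian in $(X,\sigma)$, and restore the $N$-jet at $\xi_0$ by adding a small $\psi_{\mathbf c}$. The shape so obtained satisfies the hypotheses of Proposition 5.2.

For the corresponding solution, let $x^*(t)=x(t,\xi_0)$ and $c=-x_{tX}(1,\xi_0)>0$. Then
$$
x-x^*=c\tau a+P(a,b)+O\big(|\xi-\xi_0|^{N+1}+\tau|b|+\tau a^2+\tau^2|a|\big),
$$
and this expansion can be differentiated. Since $N\alpha>1$ and $\beta>\alpha$, condition (5.1) holds with $\mu=c\tau$. Moreover
$$
u-\dot x^*=-ca+O(|b|+a^2+\tau|a|).
$$
By Lemma 5.1, the solution separates with profile $P$. Finally, $u(t,x,\nu^{1/2}y)$ solves (1.1) with viscosity $1$ and has the same profile. ∎
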